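# The Widom formula for periodic Schrödinger operators in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the two-term Szegő asymptotics for the Fermi projection of a periodic Schrödinger operator or a multiband lattice Hamiltonian, in every dimension and at every Fermi energy. Band crossings and singular Fermi surfaces are allowed. This yields a dichotomy for all Rényi entanglement entropies: either they grow like $L^{d-1}\log L$, with an explicit coefficient, or they are $O(L^{d-1})$. For $d\ge2$ both laws are stable under localized perturbations.

## 1. Introduction

### 1.1 The problem and previous results

Let $H$ be a one-particle Hamiltonian, $P=1_{(-\infty,\mu)}(H)$ its Fermi projection, and $\chi_L$ the restriction to a dilated region $L\Lambda$. The Rényi entanglement entropy of order $\alpha>0$ of the Fermi gas is
$$S_\alpha(L)=\operatorname{tr}h_\alpha(\chi_LP\chi_L),\qquad h_\alpha(t)=\frac{\log(t^\alpha+(1-t)^\alpha)}{1-\alpha},$$
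with $h_1$ defined as a limit. Starting from a conjecture of Widom [W], Gioev and Klich [GK] predicted growth of order $L^{d-1}\log L$, with a coefficient given by an integral over the Fermi surface. Numerical work [LD] suggests that the logarithm disappears when the Fermi surface has codimension at least two.

The best previous rigorous results are the following.

* **Constant coefficients.** Sobolev [S1, S2, S3] proved Widom's conjecture, and Leschke, Sobolev and Spitzer [LSS] deduced the entropy formula for $-\Delta$. Fournais, Larsen, Seiringer and Solovej [FLSS] extended the scalar formula to sets of finite perimeter; see also [KL].
* **Matrix symbols.** Bollmann and Müller [BM1] treated symbols that are smooth up to a piecewise $C^3$ jump surface. They applied this to the free Dirac operator, for which they also proved the area law at the Dirac point when $d\ge2$ [BM2].
* **Periodic potentials.** Pfirsch and Sobolev [PS] proved the formula for smooth periodic potentials in dimension one.
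* **Other potentials.** Ma and Zheng [MZ] treated smooth confining potentials in the semiclassical limit. Müller and Schulte [MS] treated compactly supported perturbations of $-\Delta$ for $\alpha>1/d$, and asked for this restriction to be removed.

To my knowledge, the problem for periodic potentials in dimension $d\ge2$ has remained open. There the symbol of $P$ acts in an infinite-dimensional space, and its jump set can have cusps and self-intersections. At band crossings it need not even have one-sided limits. We solve the problem without genericity assumptions.

### 1.2 Setting

Let $\mathfrak h$ be a separable Hilbert space, $\mathcal H=\ell^2(\mathbb Z^d;\mathfrak h)$ and $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$. Let $\pi_n$ be the projection onto the $n$-th copy of $\mathfrak h$. We write $a(D)$ for multiplication of
$$\hat u(k)=(2\pi)^{-d/2}\sum_ne^{-ik\cdot n}u(n)$$
by $a(k)$. The same notation is used for Fourier multipliers on $L^2(\mathbb R^d;\mathbb C^r)$.

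A *periodic Hamiltonian* $H$ acts on $\hat u$ by self-adjoint operators $H(k)$ that are uniformly bounded below, with $(H(k)-i)^{-1}$ compact and real analytic in $k$. By Floquet theory this includes the following.

1. The operators $(-i\nabla-A)\cdot g(-i\nabla-A)+V$ on $L^2(\mathbb R^d)$, with bounded, real, $\mathbb Z^d$-periodic coefficients and $g$ symmetric and uniformly positive definite. Here $\mathfrak h=L^2([0,1)^d)$.
2. Periodic lattice Hamiltonians with finitely many orbitals per cell and exponentially decaying hopping.

Other period lattices reduce to $\mathbb Z^d$ by a linear change of variables. Fix $\mu\in\mathbb R$. Then $P=p(D)$ with $p(k)=1_{(-\infty,\mu)}(H(k))$, and the particle density is
$$\mathcal N=(2\pi)^{-d}\int_{\mathbb T^d}\operatorname{rank}p(k)\,dk.$$

**The region.** Throughout, $\Lambda\subset\mathbb R^d$ is bounded and measurable, $|\Lambda|>0$, and
$$|\{x:\operatorname{dist}(x,\partial\Lambda)<\rho\}|\le C\rho\qquad(0<\rho\le1).\tag{1}$$
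Every bounded Lipschitz domain qualifies. By (1), $\partial(R\Lambda)$ is covered by $CR^{d-1}$ unit balls for $R\ge1$. Also $\Lambda$ has finite perimeter, with reduced boundary $\partial^*\Lambda$ and normal $\mathbf n_\Lambda$.

Put $Q_n=n+[0,1)^d$. We take $\chi_L=\bigoplus_n\chi_{L,n}$, where $\chi_{L,n}$ is any orthogonal projection in $\mathfrak h$ that equals $1$ if $Q_n\subset L\Lambda$ and $0$ if $Q_n\cap L\Lambda=\emptyset$. In both examples, multiplication by the indicator of $L\Lambda$ has this form.

**The Fermi surface.** Call $k_0$ *regular* if, almost everywhere near $k_0$,
$$p(k)=e_0(k)+1_{S_+}(k)e_+(k)+1_{S_-}(k)e_-(k).\tag{2}$$
Here $S_\pm$ are the two sides of an analytic hypersurface through $k_0$, and $e_0,e_+,e_-$ are analytic, mutually orthogonal, finite-rank projections, possibly zero.

Put $m(k_0)=\operatorname{rank}(e_++e_-)$. This is the squared Hilbert–Schmidt norm of the jump of $p$, so it is well defined. Let $\Sigma$ be the closed set of non-regular points, and let
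$$F=\{k\notin\Sigma:m(k)\ge1\}.$$
Then $F$ is an analytic hypersurface, possibly empty or not closed. We write $dS$ for $(d-1)$-dimensional Hausdorff measure, which is counting measure if $d=1$.

**Proposition 1.** *For every $H$ and $\mu$, the set $\Sigma$ is $dS$-null and $F$ has finite $dS$-measure.*

If $\mu$ is a simple eigenvalue of $H(k)$ and the band has nonzero gradient at $k$, then $k\in F$ and $m(k)=1$. In general, $m$ counts the analytic eigenvalue branches that cross $\mu$. A branch that only touches $\mu$ does not count. Two branches crossing in opposite directions count twice.

### 1.3 Results

Call $f:[0,1]\to\mathbb C$ *admissible* if it is Riemann integrable and, for some $\gamma\in(0,1]$,
$$|f(t)-tf(1)|\le C\,(t(1-t))^\gamma.$$
Every $h_\alpha$ is admissible. For $L\ge2$ and unit vectors $e$, set
$$\mathcal A_L=L^{d-1}\log L,\qquad I(f)=\int_0^1\frac{f(t)-tf(1)}{t(1-t)}\,dt,$$
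$$w_\Lambda(e)=\frac1{(2\pi)^{d+1}}\int_{\partial^*\Lambda}|\mathbf n_\Lambda\cdot e|\,dS,\qquad \mathcal C=\int_Fm\,w_\Lambda(\mathbf n_F)\,dS.$$

**Theorem A (Widom formula).** *For every $d\ge1$, every periodic Hamiltonian, every $\mu\in\mathbb R$ and every admissible $f$,*
$$\operatorname{tr}f(\chi_LP\chi_L)=f(1)\,\mathcal N|\Lambda|L^d+\mathcal C\,I(f)\,\mathcal A_L+o(\mathcal A_L).\tag{3}$$

Since $I(h_\alpha)=\pi^2(1+\alpha)/(6\alpha)$ [LSS], this gives, for every $\alpha>0$,
$$\lim_{L\to\infty}\frac{S_\alpha(L)}{L^{d-1}\log L}=\frac{1+\alpha}{24\alpha\,(2\pi)^{d-1}}\int_{\partial^*\Lambda}\int_Fm\,|\mathbf n_\Lambda\cdot\mathbf n_F|\,dS\,dS.$$

**Theorem B (dichotomy).**

1. *If $F\ne\emptyset$, then $\mathcal C>0$. This case occurs whenever $\mu$ lies in the interior of the range of a band function.*
2. *If $F=\emptyset$, then $\mathcal C=0$ and the remainder in (3) is $O(L^{d-1})$. In particular $S_\alpha(L)=O(L^{d-1})$. This case occurs whenever $\{k:\mu\in\operatorname{spec}H(k)\}$ is $dS$-null.*

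Part 2 gives the area law for graphene and for Weyl and nodal-line semimetals, with arbitrary orders of band touching.

**Theorem C (impurities).** *Let $W$ be bounded and self-adjoint, with $\|\pi_nW\|=O(|n|^{-s})$ for every $s$. Put $P_W=1_{(-\infty,\mu)}(H+W)$.*

1. *If $d\ge2$ and $\mu$ is not an eigenvalue of $H$, then Theorems A and B hold for $P_W$, with the same $\mathcal N$, $F$ and $\mathcal C$.*
2. *Let $d=1$, $H=-d^2/dx^2$ and $\mu>0$. Let $W$ be a compactly supported potential and $\Lambda$ an open interval containing $0$. Then the entropies of $P_W$ satisfy $S_\alpha(L)\sim\frac{1+\alpha}{6\alpha}\log L$ for every $\alpha>0$.*

For $H=-\Delta+V$ with $V$ bounded and periodic, there are no eigenvalues, by Thomas's argument [T]. The case $V=0$ of Theorem C removes the restriction $\alpha>1/d$ of [MS] in every dimension.

### 1.4 Method

The key idea comes from Bollmann and Müller [BM1]. Smooth matrix factors commute with the cut-offs up to area terms. They can therefore be pulled out of any monomial, leaving a weighted scalar trace. We apply this idea to local frames of Bloch functions, which determines the contribution of the regular points.

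Two further ingredients handle the singular points. Subanalytic geometry gives sharp Schatten bounds for $[\chi_L,P]$ without any control of band gaps. The weighted traces also define positive measures on $\mathbb T^d$, and we show that their limits cannot charge $\Sigma$.

## 2. Geometry of the Fermi projection

"Definable" means globally subanalytic. This class contains the semialgebraic sets and the graphs of analytic functions restricted to closed balls. It is closed under first-order definitions, such as taking closures, limits and derivatives. We use these standard facts [DM].

* **(D1)** A definable set is a finite union of analytic submanifolds, and its boundary in $\mathbb R^d$ has dimension at most $d-1$. A definable function on $\mathbb R^d$ is analytic off a closed definable set of dimension at most $d-1$.
* **(D2)** In a definable family of sets, the number of connected components is uniformly bounded. The restrictions of a definable function to lines have a uniformly bounded number of intervals of monotonicity.
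* **(D3)** (Łojasiewicz.) Let $g_1,g_2$ be continuous definable functions on a compact set, with $g_1^{-1}(0)\subset g_2^{-1}(0)$. Then $|g_2|\le C|g_1|^\sigma$ for some $\sigma>0$. In particular, such functions are Hölder continuous.

The next two lemmas are known; see [YC] for the first and [KP] for the second, which goes back to Gromov. We prove the versions we need.

**Lemma 2.** *Let $Z\subset\mathbb R^d$ be definable with $\dim Z\le e<d$. For $0<\rho\le R$, the part of $Z$ in any ball of radius $R$ is covered by $C_Z(R/\rho)^e$ balls of radius $\rho$.*

*Proof.* Take a cubical grid of mesh $\rho/\sqrt d$. The projection of $Z$ onto any set of more than $e$ coordinates is Lebesgue null. So, after a generic translation, no grid plane of dimension less than $d-e$ meets $Z$.

If a closed grid cube meets $Z$, choose a face of minimal dimension $s$ that meets $Z$. Then $s\ge d-e$. The relative boundary of this face misses $Z$. Hence its relative interior contains a component of $Z\cap\Pi$, where $\Pi$ is the plane of the face.

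There are $O((R/\rho)^{d-s})$ relevant $s$-planes, and each carries $O(1)$ components by (D2). Each component accounts for at most $2^d$ cubes. ∎

**Lemma 3.** *Let $\beta:\mathbb R^d\to\mathbb R$ be bounded, definable and compactly supported, and let $N\ge1$. There is a compact definable set $Z$ with $\dim Z\le d-1$, off which $\beta$ is smooth, such that*
$$|\partial^\nu\beta(k)|\le C\rho^{-|\nu|}\operatorname{osc}_{B(k,\rho)}\beta\qquad\text{if }B(k,\rho)\cap Z=\emptyset,\ 1\le|\nu|\le N.$$

*Proof.* Choose finitely many unit vectors $v$ such that, for each $s\le N$, the operators $\partial_v^s$ span all derivatives of order $s$. Let $Z_0\subset\operatorname{supp}\beta$ be the exceptional set from (D1). Let $Z$ be the union of $Z_0$ and the boundaries of the sets $\{k\notin Z_0:\partial_v^s\beta(k)>0\}$ for $s\le N+1$.

On a ball missing $Z$, none of these derivatives changes sign. Hence $t\mapsto\partial_v^s\beta(k+tv)$ is monotone there for $s\le N$.

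If $g'$ is monotone on $[-\delta,\delta]$, then $|g'(0)|\le\delta^{-1}\operatorname{osc}g$. Indeed, on one half of the interval $g'$ keeps its sign and $|g'|\ge|g'(0)|$. Apply this successively to $\beta,\partial_v\beta,\dots,\partial_v^{N-1}\beta$, with $\delta=\rho/(2N)$. ∎

**Charts.** Given $k_0$, choose $\mu'>\mu$ outside $\operatorname{spec}H(k_0)$. Near $k_0$, the spectral projection of $H(k)$ below $\mu'$ is analytic and has constant finite rank $r$. Choose analytic isometries $U(k):\mathbb C^r\to\mathfrak h$ onto its range. Then $h(k)=U(k)^*H(k)U(k)$ is an analytic Hermitian matrix.

A *chart* is a ball $B$ about $k_0$, of radius less than $1/2$, such that all this holds near the closure of the doubled ball $2B$. We regard these balls as subsets of both $\mathbb T^d$ and $\mathbb R^d$. Take a continuous semialgebraic $\zeta:\mathbb R^d\to[0,1]$ that equals $1$ on $B$ and vanishes outside $2B$. Then
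$$b=\zeta\,1_{(-\infty,\mu)}(h)\quad\text{satisfies}\quad p=UbU^*\ \text{ on }B.\tag{4}$$
The function $b$ has compact support and $\|b\|\le1$. It is definable, because a spectral projection is a semialgebraic function of the matrix.

**Proof of Proposition 1.** In a chart, $b$ is analytic off a compact definable set $Z$ with $\dim Z\le d-1$. The points of $B\setminus Z$ are regular with $m=0$. Thus $F\cap B\subset Z$, which has finite measure by Lemma 2.

Up to a $dS$-null set, $Z$ is a finite union of analytic hypersurfaces. Flatten one of them locally to $\{t=0\}$ in analytic coordinates $(y,t)$. It suffices to show that $(y,0)$ is regular for almost every $y$.

We claim that for almost every $y$, the matrix $h$ is diagonalized near $(y,0)$ by an analytic unitary. We use induction on the size of the matrix, as in the usual proof of Rellich's theorem. Subtracting a scalar function, assume $\operatorname{tr}h=0$.

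If $h\equiv0$ there is nothing to prove. Otherwise $h=t^s\tilde h$, with $\tilde h$ analytic and $\tilde h(\cdot,0)\not\equiv0$. For almost every $y$, the matrix $\tilde h(y,0)$ is nonzero and traceless, so it has two distinct eigenvalues. Near such a point, Riesz projections split $\tilde h$, and hence $h$, into two smaller analytic blocks. The induction hypothesis, applied in countably many such neighbourhoods, proves the claim.

For each resulting analytic eigenvalue $\lambda$ of the original matrix, either $\lambda\equiv\mu$, or $\lambda-\mu=t^sg$ with $g(y,0)\ne0$ for almost every $y$. So, near almost every $(y,0)$, each function $1_{\{\lambda<\mu\}}$ agrees almost everywhere with one of $0$, $1$, $1_{\{t>0\}}$, $1_{\{t<0\}}$. Grouping the eigenprojections accordingly gives (2). ∎

## 3. Schatten estimates

Let $\|\cdot\|_q$ be the Schatten (quasi-)norm. We use
$$\|A+A'\|_q^q\le\|A\|_q^q+\|A'\|_q^q\quad(q\le1),\qquad \|A\|_q^q\le\|A\|^{q-q'}\|A\|_{q'}^{q'}\quad(q'\le q).\tag{5}$$
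Fix $q\in(0,1]$ and an integer $N>2d/q$. Write $1_L$ for multiplication by $1_{L\Lambda}$ on $L^2(\mathbb R^d;\mathbb C^r)$.

Suppose that $p=UbU^*$ almost everywhere on a ball $B$ of radius less than $1$. Here $U$ is a smooth family of isometries $\mathbb C^r\to\mathfrak h$, and $b$ is a bounded matrix function on $\mathbb R^d$. Define a partial isometry $\mathcal U:L^2(\mathbb R^d;\mathbb C^r)\to\mathcal H$ by
$$\widehat{\mathcal Uu}=1_BU\hat u.$$
For real $\varphi\in C_c^\infty(B)$, put $J_\varphi=\mathcal U\varphi(D)=\varphi(D)\mathcal U$. Multiplying symbols gives
$$\begin{aligned}J_\varphi^*J_\varphi&=\varphi^2(D),&J_\varphi^*P&=b(D)J_\varphi^*,\\ \varphi(D)P&=J_\varphi\,\mathcal U^*P,&\varphi^2(D)P&=J_\varphi b(D)J_\varphi^*.\end{aligned}\tag{6}$$

**Lemma 4.**

(a) *If a scalar function $a$ is supported in a ball of radius $\rho\ge1/L$ and $|\partial^\nu a|\le M\rho^{-|\nu|}$ for $|\nu|\le N$, then $\|[1_L,a(D)]\|_q^q\le CM^q(L\rho)^{d-1}$.*

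(b) *If $a$ is supported in a ball of radius $1/L$ and $|a|\le M$, then $\|[1_L,a(D)]\|_q\le CM$.*

(c) *$\|\chi_LJ_\varphi-J_\varphi1_L\|_q^q\le C_\varphi L^{d-1}$, and $\sup_n\|\pi_nJ_\varphi\|_q<\infty$.*

*Proof.* Let $\kappa$ be a Hilbert-space-valued function whose derivatives of order at most $N$ are bounded by $M$ on the triple of a unit cube $Q$. Then the operator
$$L^2(Q)\ni u\mapsto\int_Q\kappa(y)u(y)\,dy\quad\text{has }\|\cdot\|_q\le CM.\tag{7}$$
To see this, cut $\kappa$ off smoothly and expand it in a Fourier series on the tripled cube. The operator becomes a sum over $z\in\mathbb Z^d$ of rank-one operators of norm at most $CM\langle z\rangle^{-N}$.

(a) By dilation and modulation, assume that $a$ is supported in $B(0,1)$ and replace $L$ by $R=L\rho\ge1$. The convolution kernel of $a(D)$ and its derivatives are $O(M\langle x\rangle^{-N})$. By (7),
$$\|1_{Q_n}a(D)1_{Q_{n+z}}\|_q\le CM\langle z\rangle^{-N}.$$
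The corresponding block of the commutator vanishes unless the convex hull of $Q_n\cup Q_{n+z}$ meets $\partial(R\Lambda)$. For fixed $z$, this happens for at most $CR^{d-1}\langle z\rangle^d$ values of $n$. Now sum the $q$-th powers, using $Nq>2d$.

(b) Dilate and modulate so that $L=1$ and the ball is $B(0,1)$. Apply (7), on finitely many cubes in the variable $k$, to $\kappa(k)=e^{ik\cdot x}|_\Lambda\in L^2(\Lambda)$. This gives $\|1_La(D)\|_q\le CM$. Taking adjoints gives the same bound for $a(D)1_L$.

(c) We have $(J_\varphi u)(n)=\int K(n-y)u(y)\,dy$, where
$$K(x)=(2\pi)^{-d}\int e^{ik\cdot x}\varphi(k)U(k)\,dk$$
is a Schwartz function with $r$ columns in $\mathfrak h$. By (7), $\|\pi_nJ_\varphi1_{Q_{n+z}}\|_q\le C\langle z\rangle^{-N}$. Summing over $z$ gives the second assertion. The counting argument of (a) gives the first. ∎

The next proof is a multiscale argument in the spirit of [S2].

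**Lemma 5.** *Let $\beta$ be bounded, definable and compactly supported. Then*
$$\|[1_L,\beta(D)]\|_q^q\le C\mathcal A_L.$$
*If $\beta$ agrees almost everywhere with a function that is continuous off a closed $dS$-null set, the bound improves to $CL^{d-1}$.*

*Proof.* We may assume that $\beta$ is real. Take $Z$ from Lemma 3 and put $\rho_j=2^{-j}$. Let $\eta_j$ be a standard mollifier supported in $B(0,\rho_j)$. Choose smooth $\zeta_j$ with $|\partial^\nu\zeta_j|\le C_\nu\rho_j^{-|\nu|}$, equal to $1$ where $\operatorname{dist}(\cdot,Z)\le\rho_j$ and to $0$ where $\operatorname{dist}(\cdot,Z)\ge2\rho_j$.

Set $r_j=\zeta_j(\beta-\beta*\eta_j)$ and
$$a_j=r_j-r_{j+1}=(\zeta_j-\zeta_{j+1})(\beta-\beta*\eta_j)+\zeta_{j+1}\,\beta*(\eta_{j+1}-\eta_j).$$
The factor $\zeta_j-\zeta_{j+1}$ vanishes within distance $\rho_j/2$ of $Z$. So $a_j$ is smooth, and Lemma 3 gives
$$|\partial^\nu a_j(k)|\le C\rho_j^{-|\nu|}\operatorname{osc}_{B(k,\rho_j)}\beta,\qquad|\nu|\le N.$$
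Let $j_L$ be the least integer with $\rho_{j_L}\le1/L$, and write
$$\beta=(\beta-r_0)+\sum_{0\le j<j_L}a_j+r_{j_L}.$$
We estimate the contribution of each term to $\|[1_L,\beta(D)]\|_q^q$.

The first term is a fixed function in $C_c^\infty$, so it contributes $O(L^{d-1})$ by Lemma 4(a). The last is uniformly bounded and, by Lemma 2, supported in $O(L^{d-1})$ balls of radius $1/L$. It contributes $O(L^{d-1})$ by Lemma 4(b).

Split $a_j$ by a smooth partition of unity subordinate to balls $B(c,\rho_j)$, with centres on a grid of mesh comparable to $\rho_j$. Nonzero pieces have centres within $3\rho_j$ of $Z$, so there are $O(\rho_j^{1-d})$ of them. By Lemma 4(a),
$$\|[1_L,a_j(D)]\|_q^q\le C(L\rho_j)^{d-1}\sum_c\big(\operatorname{osc}_{B(c,2\rho_j)}\beta\big)^q\le CL^{d-1},\tag{8}$$
where $c$ runs over these centres. Summing over $j<j_L$ proves the first assertion.

For the second assertion, begin by replacing $\beta(k)$ with $\limsup_{k'\to k,\ k'\notin Z_0}\beta(k')$, where $Z_0$ is the exceptional set from (D1). This definable function gives the same operator. It coincides with the given continuous version off the closed null set. Hence the closure $\Sigma'$ of its set of discontinuities is compact, definable and $dS$-null. Thus $\dim\Sigma'\le d-2$, and $\Sigma'$ is empty if $d=1$. We apply the construction above to this new $\beta$.

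Put $\delta(k)=\min\{1,\operatorname{dist}(k,\Sigma')\}$. The product $\delta\beta$ is continuous and definable. By (D3) it is Hölder continuous, with some exponent $2\sigma\in(0,1]$. Since $\delta$ is Lipschitz and $\beta$ is bounded,
$$\delta(k)\,|\beta(k)-\beta(k')|\le C|k-k'|^{2\sigma}\qquad(|k-k'|\le2).$$
So the oscillation in (8) is $O(\rho_j^\sigma)$ when $\delta(c)\ge\rho_j^\sigma$.

The remaining centres lie within $\rho_j^\sigma$ of $\Sigma'$. Apply Lemma 2 first to $\Sigma'$ at scale $\rho_j^\sigma$, and then to $Z$ in a fixed dilate of each covering ball. The number of remaining centres is at most
$$C\rho_j^{-\sigma(d-2)}\,(\rho_j^{\sigma-1})^{d-1}=C\rho_j^{\sigma+1-d}.$$
Therefore (8) improves to $CL^{d-1}\rho_j^{\sigma q}$, which is summable in $j$. ∎

**Proposition 6.** *For every $q>0$,*
$$\|[\chi_L,P]\|_q^q\le C\mathcal A_L,\qquad\text{and}\qquad\|[\chi_L,P]\|_q^q\le CL^{d-1}\ \text{ if }F=\emptyset.\tag{9}$$
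*Moreover, for real $\varphi\in C^\infty(\mathbb T^d)$,*
$$\|[\chi_L,\varphi(D)]P\|_1\le C_\varphi L^{d-1},\qquad\sup_n\|\pi_nP\|_q<\infty.\tag{10}$$

*Proof.* By (5) we may take $q\le1$. Choose finitely many real smooth $\theta_i$, each supported in a chart, with $\sum\theta_i^2=1$. By (4) and (6),
$$P=\sum_iJ_{\theta_i}b_i(D)J_{\theta_i}^*.\tag{11}$$
For each summand,
$$[\chi_L,Jb(D)J^*]=(\chi_LJ-J1_L)b(D)J^*+J[1_L,b(D)]J^*+Jb(D)(1_LJ^*-J^*\chi_L).$$
Apply Lemma 4(c) to the outer terms and Lemma 5 to the entries of $b$. If $F=\emptyset$, then $p$ has an analytic version off $\Sigma$, so the improved bound of Lemma 5 applies. This proves (9).

For (10), use (11), Lemma 4(c) and the identity
$$[\chi_L,\varphi(D)]J_\theta=(\chi_LJ_{\varphi\theta}-J_{\varphi\theta}1_L)-\varphi(D)(\chi_LJ_\theta-J_\theta1_L).\qquad∎$$

## 4. The scalar model

For an operator $A$, a projection $\chi$ and an integer $l\ge0$, define
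$$Y_l(A,\chi)=(\chi A)^{l+1}(1-\chi).$$
If $A$ is an orthogonal projection, then
$$Y_lY_l^*=f_l(\chi A\chi),\qquad f_l(t)=t^{2l+1}(1-t),\qquad I(f_l)=\frac1{2l+1}.\tag{12}$$

The following estimate is of the type used by Gioev [G]. We write $\operatorname{TV}$ for total variation and $u_L=u(\cdot/L)$.

**Lemma 7.** *If $u$ and $a$ are bounded, compactly supported functions of bounded variation on $\mathbb R^d$, then*
$$\limsup_{L\to\infty}\mathcal A_L^{-1}\|[u_L,a(D)]\|_2^2\le C_d\,\|u\|_\infty\operatorname{TV}(u)\,\|a\|_\infty\operatorname{TV}(a).$$

*Proof.* Let $K$ be the convolution kernel of $a(D)$. The squared norm equals
$$\int|K(z)|^2\,\|u_L(\cdot+z)-u_L\|_{L^2}^2\,dz.$$
The second factor is at most $\min\{2\|u\|_\infty\operatorname{TV}(u)L^{d-1}|z|,\ 4L^d\|u\|_{L^2}^2\}$. By Plancherel,
$$\int|K(z)|^2|e^{iy\cdot z}-1|^2\,dz\le C\|a\|_\infty\operatorname{TV}(a)\,|y|.$$
Averaging over $|y|\le1/R$ gives $\int_{|z|\ge R}|K|^2\le C\|a\|_\infty\operatorname{TV}(a)/R$.

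Thus each of the $O(\log L)$ dyadic shells in $1\le|z|\le L$ contributes at most $L^{d-1}$ times a constant of the asserted form. The regions $|z|\le1$ and $|z|\ge L$ contribute $O(L^{d-1})$. ∎

**Proposition 8.** *Let $\Gamma\subset\mathbb R^d$ be a bounded smooth domain, and let $\varphi\in C_c^\infty(\mathbb R^d)$ be real. Then*
$$\lim_{L\to\infty}\mathcal A_L^{-1}\|\varphi(D)Y_l(1_\Gamma(D),1_L)\|_2^2=\frac1{2l+1}\int_{\partial\Gamma}\varphi^2\,w_\Lambda(\mathbf n_\Gamma)\,dS.$$

*Proof.* Put $G=1_\Gamma(D)$. We use two published results.

* If $\Lambda$ is a bounded open set with $C^1$ boundary, $\psi\in C_c^\infty(\mathbb R^d)$, and $f$ is a polynomial with $f(0)=f(1)=0$, then
$$\operatorname{tr}[\psi(D)f(1_LG1_L)]=I(f)\,\mathcal A_L\int_{\partial\Gamma}\psi\,w_\Lambda(\mathbf n_\Gamma)\,dS+o(\mathcal A_L).$$
This is the weighted formula for monomials in [BM1, §3.2], with the scalar symbols $A=1$ and $B=\psi$. It rests on [S3, Theorem 4.1] and, for $d=1$, on [W].
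* A bounded set of finite perimeter can be approximated in the $BV$ norm by bounded open sets with $C^1$ boundary. This is Quentin de Gromard's strong approximation theorem [Q]. For $d=1$ no approximation is needed.

By (12), the first result proves the proposition for $C^1$ boundaries.

For general $\Lambda$, choose a $C^1$ set $\Lambda'$ such that $u=1_\Lambda$, $u'=1_{\Lambda'}$ and $v=u-u'$ satisfy $\operatorname{TV}(v)<\varepsilon$. The number $(2\pi)^{d+1}w_\Lambda(e)$ is the total variation of the measure $\partial_eu$. Hence $|w_\Lambda-w_{\Lambda'}|\le\varepsilon$.

Write $Y_l(G,u_L)=(u_LG)^lu_L[u_L,G]$, and telescope the difference $Y_l(G,u_L)-Y_l(G,u'_L)$ from the left. In each term, commute $v_L$ to the right until it meets $[u_L,G]$, and then use
$$v_L[u_L,G]=[(vu)_L,G]-[v_L,G]u_L.$$
This gives
$$\|Y_l(G,u_L)-Y_l(G,u'_L)\|_2\le C_l\big(\|[v_L,G]\|_2+\|[(vu)_L,G]\|_2\big).$$
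Now $vu=\max(v,0)$, so $\operatorname{TV}(vu)<\varepsilon$. By Lemma 7, the right side is at most $C(\varepsilon\mathcal A_L)^{1/2}$ for large $L$, with $C$ independent of $\varepsilon$. Let $\varepsilon\to0$. ∎

## 5. Proof of Theorems A and B

Put $T_L=\chi_LP\chi_L$. Fix $l$ and write $Y=Y_l(P,\chi_L)$.

### Step 1. Removing the Bloch frame

**Lemma 9.** *In the situation of (6), with $Y^0=Y_l(b(D),1_L)$,*
$$\|\varphi(D)Y\|_2=\|\varphi(D)Y^0\|_2+O(L^{(d-1)/2}).$$

*Proof.* Write $A\approx A'$ if $\|A-A'\|_2^2=O(L^{d-1})$. For uniformly bounded operators, this follows from $\|A-A'\|_1=O(L^{d-1})$.

Put $J=J_\varphi$. By Lemma 4(c) and (6), $J^*\chi_L\approx1_LJ^*$ and $J^*P=b(D)J^*$. Moving $J^*$ through the product gives
$$J^*Y\approx Y^0J^*.$$
On the right, $\|Y^0J^*\|_2=\|Y^0\varphi(D)\|_2$ by (6). Also $Y^0\varphi(D)\approx\varphi(D)Y^0$ by Lemma 4(a).

On the left, write $Y=\chi_LPA$ with $\|A\|\le1$. By (10), (6) and Lemma 4(c),
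$$\varphi(D)Y\approx\chi_L\varphi(D)PA=\chi_LJ\,\mathcal U^*PA\approx J1_L\,\mathcal U^*PA.$$
The last operator maps into the range of $\mathcal U$, on which $\mathcal U^*$ is isometric. Since $\mathcal U^*\varphi(D)=J^*$, we obtain
$$\|J^*Y\|_2=\|\varphi(D)Y\|_2+O(L^{(d-1)/2}).\qquad∎$$

### Step 2. Moments

Define positive measures on $\mathbb T^d$ by
$$\tau_L(\psi)=\mathcal A_L^{-1}\operatorname{tr}[\psi(D)YY^*],\qquad\psi\in C(\mathbb T^d).$$
Their total masses are $\mathcal A_L^{-1}\operatorname{tr}f_l(T_L)$, which are bounded by (9). Let $\tau$ be any weak limit along a sequence $L\to\infty$. We identify $\tau$.

*Regular points.* Near a regular point, choose analytic orthonormal frames for $e_0,e_+,e_-$ in (2). On a small ball $B$, this gives
$$p=U\operatorname{diag}(1_{\Gamma_1},\dots,1_{\Gamma_r})U^*$$
almost everywhere, with bounded smooth domains $\Gamma_i$. Exactly $m$ of them satisfy $\partial\Gamma_i\cap B=F\cap B\neq\emptyset$, and the others contain $B$.

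For this diagonal symbol, $Y^0$ is a direct sum of scalar operators. Lemma 9 and Proposition 8 give
$$\tau(\varphi^2)=\frac1{2l+1}\int_F\varphi^2\,m\,w_\Lambda(\mathbf n_F)\,dS$$
for all real $\varphi\in C_c^\infty(B)$. Such squares span $C_c^\infty(B)$. This determines $\tau$ on the open set $\mathbb T^d\setminus\Sigma$, where its mass is $\mathcal C/(2l+1)$.

*Singular points.* Let $B$ be a chart, with $b$ as in (4), and let $B(k,2\rho)\subset B$. Choose $\varphi\in C_c^\infty(B(k,2\rho))$ with $0\le\varphi\le1$, $\varphi=1$ on $B(k,\rho)$ and $|\nabla\varphi|\le C/\rho$. By Lemma 4(a),
$$\varphi(D)Y^0\approx(1_Lb(D))^l\,1_L(\varphi b)(D)(1-1_L).$$
Lemmas 9 and 7 therefore give
$$\tau(B(k,\rho))\le\limsup_{L\to\infty}\mathcal A_L^{-1}\|[1_L,(\varphi b)(D)]\|_2^2\le C\sum_{i,i'}\operatorname{TV}(\varphi b_{ii'}).$$

By (D2), the variation of $b_{ii'}$ along lines is uniformly bounded. The same holds for $\varphi b_{ii'}$, uniformly in $k$ and $\rho$. Integrating over the axis-parallel lines that meet $B(k,2\rho)$ gives $\operatorname{TV}(\varphi b_{ii'})\le C\rho^{d-1}$. Hence
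$$\tau(B(k,\rho))\le C\rho^{d-1}.$$
Since $\Sigma$ is $dS$-null, it follows that $\tau(\Sigma)=0$.

Every limit $\tau$ thus has mass $\mathcal C/(2l+1)$, and so
$$\lim_{L\to\infty}\mathcal A_L^{-1}\operatorname{tr}f_l(T_L)=\frac{\mathcal C}{2l+1}\qquad(l\ge0).\tag{13}$$

### Step 3. Admissible functions

Each block $\pi_nP\pi_n$ is nonnegative and has trace $\mathcal N$. Only $O(L^{d-1})$ cells meet $\partial(L\Lambda)$. Hence
$$\operatorname{tr}T_L=\mathcal N|\Lambda|L^d+O(L^{d-1}).\tag{14}$$
We may therefore assume $f(1)=0$, so that $|f(t)|\le C(t(1-t))^\gamma$.

Let $t_i$ be the nonzero eigenvalues of $T_L$. By (13), the even moments of the positive measures
$$\omega_L=\mathcal A_L^{-1}\sum_it_i(1-t_i)\,\delta_{t_i}$$
converge to those of $\mathcal C\,dt$ on $[0,1]$. Even polynomials are dense in $C[0,1]$, so $\omega_L\to\mathcal C\,dt$ weakly. Squeezing between continuous functions extends the convergence to Riemann integrable functions. This proves (3) for $f\cdot1_{\{t(1-t)\ge\varepsilon\}}$, for each $\varepsilon>0$.

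Put $X=\chi_LP(1-\chi_L)=\chi_L[\chi_L,P]$. Then $XX^*=T_L(1-T_L)$, so (9) gives
$$\sum_{t_i(1-t_i)<\varepsilon}|f(t_i)|\le C\varepsilon^{\gamma/2}\|X\|_\gamma^\gamma\le C\varepsilon^{\gamma/2}\mathcal A_L.\tag{15}$$
Letting $\varepsilon\to0$ proves Theorem A. ∎

### Step 4. The dichotomy

If $w_\Lambda(e)=0$, then $1_\Lambda$ is invariant under translations along $e$. This is impossible for a bounded set of positive measure. Hence $F\ne\emptyset$ implies $\mathcal C>0$.

If $F=\emptyset$ and $f(1)=0$, then $|\operatorname{tr}f(T_L)|\le C\|X\|_{2\gamma}^{2\gamma}\le CL^{d-1}$ by (9). Together with (14), this gives the stated remainder.

It remains to check the two criteria. The function $p$ is analytic off the closed set $\{k:\mu\in\operatorname{spec}H(k)\}$, so this set contains $F$. If it is $dS$-null, the hypersurface $F$ is empty.

Finally, suppose $F=\emptyset$. A closed $dS$-null set does not disconnect $\mathbb T^d$, so $\operatorname{rank}p$ is constant almost everywhere. If $\mu$ were interior to the range of the $i$-th band function, then $\operatorname{rank}p\ge i$ on one nonempty open set and $\operatorname{rank}p<i$ on another. This contradiction completes the proof of Theorem B. ∎

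## 6. Proof of Theorem C

We compare spectral projections through Sylvester equations on dyadic energy shells. A decomposition of this kind also appears in [MZ].

Let $A,A'$ be self-adjoint, with $\operatorname{spec}A\subset[a-\rho,a+\rho]$ and $\operatorname{dist}(a,\operatorname{spec}A')\ge2\rho$. Suppose that $Z$ is bounded and $AZ-ZA'=K$ on the domain of $A'$. Then
$$Z=(A-a)Z(A'-a)^{-1}-K(A'-a)^{-1}.\tag{16}$$
Iterating gives $Z=-\sum_{s\ge0}(A-a)^sK(A'-a)^{-s-1}$. Therefore
$$\|Z\|_q\le C_q\,\rho^{-1}\|K\|_q\qquad(q>0).\tag{17}$$

**Proposition 10.** *Let $d\ge1$, and suppose that $\mu$ is not an eigenvalue of $H$. Then*
$$\|(P_W-P)\chi_L\|_q^q=O(L^\varepsilon)\qquad\text{for all }q,\varepsilon>0.$$

*Proof.* Assume $q\le1$, and shift the energy so that $\mu=0$. Let $E$ be the spectral measure of $H$. Choose $c>0$ such that $\|W\|\le c/4$, $H\ge-c/4$ and $H+W\ge-c/4$. Put $G=E((-\infty,c))$.

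Applying (10) at the Fermi energy $c$ gives, for every $q'\in(0,1]$,
$$\|G\chi_L\|_{q'}^{q'}\le CL^d,\qquad\|GW\|_{q'}^{q'}\le\sum_n\|G\pi_n\|_{q'}^{q'}\|\pi_nW\|^{q'}<\infty.\tag{18}$$
We split $P_W-P$ by inserting three kinds of spectral projections of $H$ on the right.

*Energies very close to $0$.* Put $E_\delta=E([-\delta,\delta))$. As in (14),
$$\|E_\delta\chi_L\|_2^2\le CL^d\int_{\mathbb T^d}\operatorname{rank}1_{[-\delta,\delta)}(H(k))\,dk.$$
In a chart, and for small $\delta$, the integrand is bounded and vanishes unless $|\det h(k)|\le C\delta$. The analytic function $\det h$ is not identically zero, since $0$ is not an eigenvalue of $H$. By (D3), such points $k$ lie within $C\delta^\sigma$ of its zero set. By Lemma 2, they form a set of measure $O(\delta^\sigma)$.

Put $\delta_j=c2^{-j}$. We can thus choose $j_L$ with $2^{j_L}\le CL^s$, where $s$ depends on $q$, such that $\|E_{\delta_{j_L}}\chi_L\|\le L^{-2d/q}$. Then (5) and (18), with $q'=q/2$, give
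$$\|(P_W-P)E_{\delta_{j_L}}\chi_L\|_q^q\le C.$$

*High energies.* Consider $Z=(P_W-P)(1-G)=P_W(1-G)$. Let $A$ be the restriction of $H+W$ to $\operatorname{ran}P_W$, and let $A'$ be its compression to $\operatorname{ran}(1-G)$. Then $\|A\|\le c/4$, $A'\ge3c/4$, and
$$AZ-ZA'=P_WGW(1-G).$$
By (17) and (18), $\|Z\|_q<\infty$.

*Dyadic shells.* Let $0\le j<j_L$. For $\Delta=[\delta_{j+1},\delta_j)$ put $\Pi=P_W$, and for $\Delta=[-\delta_j,-\delta_{j+1})$ put $\Pi=1-P_W$. In both cases $(P_W-P)E(\Delta)=\pm Z^*$, where $Z=E(\Delta)\Pi$.

Take $A=H|_{\operatorname{ran}E(\Delta)}$ and $A'=(H+W)|_{\operatorname{ran}\Pi}$. The separation condition holds with $a$ the midpoint of $\Delta$ and $\rho=\delta_j/4$. Moreover,
$$AZ-ZA'=-E(\Delta)W\Pi.\tag{19}$$
Since $\|Z\|\le1$ and $E(\Delta)\le G$, (17) and (18) give, for every $q'\in(0,q]$,
$$\|Z\|_q^q\le\|Z\|_{q'}^{q'}\le C_{q'}2^{jq'}.$$
The sum over $j<j_L$ is $O(L^{sq'})$. Choose $q'$ with $sq'\le\varepsilon$. ∎

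**Proof of Theorem C(1).** Take $\varepsilon<1/2$. Since $d\ge2$, Proposition 10 shows that (9) and (14) remain true for $P_W$. Telescoping gives
$$\|Y_l(P_W,\chi_L)-Y_l(P,\chi_L)\|_2\le(l+1)\|\chi_L(P_W-P)\|_2=o(\mathcal A_L^{1/2}),$$
so (13) remains true as well. The trace estimates in Steps 3 and 4 use only (9), (13) and (14). ∎

**Proof of Theorem C(2).** We show that in this case each dyadic shell contributes only $O(1)$.

For large $j$, $E(\Delta)$ is the Fourier projection onto two intervals of length $O(2^{-j})$. Expand $e^{-ikx}$, for $x\in\operatorname{supp}W$, in a Taylor series in $k$ about the midpoint of each interval. The term of order $s$ gives a rank-one operator of norm at most $C^{s+1}2^{-j(s+1/2)}/s!$. So the right side of (19) equals $K'+K''$, with
$$\operatorname{rank}K'\le2,\qquad\|K''\|_q\le C2^{-3j/2}.$$

Split $Z=Z'+Z''$ accordingly. By (17), $\|Z''\|_q\le C$, and therefore $\|Z'\|\le C$. We now use the displacement-rank argument of [BT]. Iterating (16) $s$ times writes $Z'$ as an operator of rank at most $2s$ plus an operator of norm at most $2^{-s}\|Z'\|$. So the singular values of $Z'$ decay geometrically, and $\|Z\|_q\le C$ uniformly in $j$.

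There are $O(\log L)$ shells, so $\|(P_W-P)\chi_L\|_q^q=O(\log L)$. Hence (15) holds for $P_W$.

Under the present hypotheses, the main theorem of [MS] gives (3) for $P_W$ whenever $f$ is piecewise continuous, symmetric about $1/2$, and zero near $0$ and $1$. Here $\mathcal C=\pi^{-2}$. Apply it to $h_\alpha1_{\{t(1-t)\ge\varepsilon\}}$ and let $\varepsilon\to0$, using (15). ∎

## References

[BM1] L. Bollmann, P. Müller, The Widom–Sobolev formula for discontinuous matrix-valued symbols, *J. Funct. Anal.* 287 (2024).

[BM2] L. Bollmann, P. Müller, Enhanced area law in the Widom–Sobolev formula for the free Dirac operator in arbitrary dimension, arXiv:2405.14356.

[BT] B. Beckermann, A. Townsend, On the singular values of matrices with displacement structure, *SIAM J. Matrix Anal. Appl.* 38 (2017).

[DM] L. van den Dries, C. Miller, Geometric categories and o-minimal structures, *Duke Math. J.* 84 (1996).

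[FLSS] S. Fournais, M. D. Larsen, R. Seiringer, J. P. Solovej, The Widom conjecture with optimal regularity assumptions, in M. D. Larsen's PhD thesis, University of Copenhagen, 2026.

[G] D. Gioev, Szegő limit theorem for operators with discontinuous symbols and applications to entanglement entropy, *Int. Math. Res. Not.* (2006).

[GK] D. Gioev, I. Klich, Entanglement entropy of fermions in any dimension and the Widom conjecture, *Phys. Rev. Lett.* 96 (2006).

[KL] A. Kulikov, M. D. Larsen, Sharp estimates for eigenvalues of localization operators with applications to area laws, arXiv:2603.23832.

[KP] K. Kurdyka, W. Pawłucki, Subanalytic version of Whitney's extension theorem, *Studia Math.* 124 (1997).

[LD] W. Li, L. Ding, R. Yu, T. Roscilde, S. Haas, Scaling behavior of entanglement in two- and three-dimensional free-fermion systems, *Phys. Rev. B* 74 (2006).

[LSS] H. Leschke, A. V. Sobolev, W. Spitzer, Scaling of Rényi entanglement entropies of the free Fermi-gas ground state: a rigorous proof, *Phys. Rev. Lett.* 112 (2014).

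[MS] P. Müller, R. Schulte, Stability of a Szegő-type asymptotics, *J. Math. Phys.* 64 (2023); arXiv:2104.12765.

[MZ] P. Ma, D. Zheng, Widom asymptotics for spatial compressions of Schrödinger spectral projections, arXiv:2610.29076.

[PS] B. Pfirsch, A. V. Sobolev, Formulas of Szegő type for the periodic Schrödinger operator, *Comm. Math. Phys.* 358 (2018).

[Q] T. Quentin de Gromard, Strong approximation of sets in $BV(\Omega)$, *Proc. Roy. Soc. Edinburgh Sect. A* 138 (2008); see also *C. R. Math.* 348 (2010), 369–372.

[S1] A. V. Sobolev, Pseudo-differential operators with discontinuous symbols: Widom's conjecture, *Mem. Amer. Math. Soc.* 222 (2013).

[S2] A. V. Sobolev, On the Schatten–von Neumann properties of some pseudo-differential operators, *J. Funct. Anal.* 266 (2014).

[S3] A. V. Sobolev, Wiener–Hopf operators in higher dimensions: the Widom conjecture for piece-wise smooth domains, *Integral Equations Operator Theory* 81 (2015).

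[T] L. E. Thomas, Time dependent approach to scattering from impurities in a crystal, *Comm. Math. Phys.* 33 (1973).

[W] H. Widom, On a class of integral operators with discontinuous symbol, in *Toeplitz Centennial*, Birkhäuser, 1982.
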